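# Watkins's conjecture for semistable elliptic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $2^{\operatorname{rank}E(\mathbb Q)}$ divides the modular degree of every semistable elliptic curve $E/\mathbb Q$. We also prove the stronger divisibility by the order of the 2-Selmer group for curves of arbitrary conductor that have no rational 2-torsion and satisfy a mild condition on the discriminant.

## 1. Introduction

Let $E/\mathbb Q$ be an elliptic curve with conductor $N$ and minimal discriminant $\Delta$. Its modular degree $m_E$ is the least degree of a nonconstant map $\phi:X_0(N)\to E$ over $\mathbb Q$. Write $v$ for the 2-adic valuation. Watkins [Wa] conjectured that
$$\operatorname{rank}E(\mathbb Q)\le v(m_E).$$

**Previous results.**

* Calegari–Emerton [CE] and Yazdani [Ya] studied the case $v(m_E)=0$. They showed that the rank is then zero, except possibly for prime conductor and even analytic rank.
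* For prime conductor, positive rank and root number $+1$, Kazalicki–Slijepčević [KS], extending Kazalicki–Kohen [KK], proved in 2026 that $4\mid m_E$. This gives the conjecture for such curves of rank 2.
* Comparing descent bounds with the powers of 2 that come from Atkin–Lehner involutions or from twisting proves the conjecture in various families with rational 2-torsion [DK, CP, EP, Caro]. The powers of 2 obtained in this way are accounted for by the bad primes.
* Dummigan [Du] deduced the conjecture for a class of curves from a conjectural 2-adic $R=\mathbb T$ theorem. He also showed that the usual Taylor–Wiles primes cannot prove that theorem.

**New results.** Neither theorem restricts the rank.

**Theorem A.** *Every semistable elliptic curve $E/\mathbb Q$ satisfies $\operatorname{rank}E(\mathbb Q)\le v(m_E)$.*

**Theorem B.** *Let $E/\mathbb Q$ have any conductor. Assume*

**(H)** *$E(\mathbb Q)[2]=0$, and $\operatorname{ord}_{p_0}\Delta$ is odd for some odd prime $p_0$.*

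*If $\Delta>0$, assume also that the Kodaira type at $p_0$ is not $\mathrm{III}$ or $\mathrm{III}^*$. Then*
$$\dim_{\mathbb F_2}\operatorname{Sel}_2(E)\le v(m_E).$$
*Under (H) alone, $\dim\operatorname{Sel}_2(E)\le v(m_E)+1$.*

For example, Watkins's conjecture holds whenever $E(\mathbb Q)[2]=0$ and the odd part of the denominator of $j(E)$ is not a square. We do not prove the whole conjecture: non-semistable curves outside the hypotheses of Theorem B are not covered.

**Method.** Following Dummigan, we relate the 2-Selmer group to deformations of $E[2]$, but we prove no $R=\mathbb T$ theorem. We use primes $q\equiv1$ modulo a high power of 2 whose Frobenius is *unipotent* on $E[2]$, unlike those of [TW]. Each gives a first-order deformation of the homology of $X_0(N)$, by a construction modelled on Venkatesh's derived Hecke operators [Ve].

A determinant identity shows that among more than $v(m_E)$ such deformations, some primitive combination gives an integral deformation of the Tate module of $E$. Global reciprocity, used as in [Fl], then bounds the Selmer group. Curves with rational 2-torsion need a separate argument (§7).

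**Notation.** Put $\mathcal O=\mathbb Z_2$, $T=T_2E$ and $V=E[2]$, with Galois representations $\rho$ and $\bar\rho$. Let $\chi$ be the 2-adic cyclotomic character and $I_p$ an inertia group at $p$. Let $E^0(\mathbb Q_p)$ be the group of points with nonsingular reduction.

## 2. A determinant lemma

Let $R$ be a commutative $\mathcal O$-algebra with an augmentation $\lambda:R\to\mathcal O$. Let $R$ act on $L=\mathcal O^h$ through $\lambda$. Suppose we are given:

* $R$-linear maps $L\xrightarrow{i}M\xrightarrow{\pi}L$ with $\pi i=\mu\in\mathcal O\setminus\{0\}$;
* an element $u\in R$ acting on $M$ as $2^b\,i\pi$;
* for $1\le j\le k$, an element $t_j\in R$ that is injective on $M$ and has $\lambda(t_j)=2^n$, and an exact sequence of $R$-modules
$$0\to M/t_jM\to M_j\to M\to0.\tag{1}$$

For $y\in R$ define a matrix $D_j(y)\in \mathrm M_h(\mathcal O/2^n)$ by
$$D_j(y)\,l=\pi\big((y-\lambda(y))\,\tilde l\,\big),\qquad \tilde l\in M_j\text{ a lift of }i(l).$$
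This does not depend on the lift, and $D_j(yy')=\lambda(y)D_j(y')+\lambda(y')D_j(y)$.

**Lemma 1.** *If $n\ge k(b+v(\mu))$, then for all $y_1,\dots,y_k\in R$,*
$$\sum_{s\in S_k}\operatorname{sgn}(s)\,D_k(y_{s(k)})\cdots D_1(y_{s(1)})\equiv0\pmod{\mu^{k-1}}.$$

*Proof.* We may assume $\lambda(y_a)=0$ for all $a$. Let $K=\bigwedge^\bullet R^k$ be the Koszul complex, in degrees $0,\dots,k$, with differential $\sum_a y_a\mathbf e_a\wedge$. Let $Q_j$ be the tensor product of the complexes $R\xrightarrow{t_l}R$ for $l\le j$, each in degrees $-1,0$. For an $R$-module $P$ put
$$\mathcal H_j(P)=H^j(K\otimes Q_j\otimes P).$$

The map $Q_j\otimes M\to Q_{j-1}\otimes M/t_jM$ is a quasi-isomorphism, and likewise for $L$. Tensoring (1) with $K\otimes Q_{j-1}$ therefore gives an $R$-linear connecting map $\xi_j:\mathcal H_{j-1}(M)\to\mathcal H_j(M)$. These maps commute with $u$, and $\pi u=2^b\mu\pi$. Hence
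$$2^{b(k-1)}(\pi\xi_ki)\cdots(\pi\xi_1i)=\pi\xi_ku\xi_{k-1}\cdots u\xi_1i=(2^b\mu)^{k-1}\,\pi\xi_k\cdots\xi_1i.\tag{2}$$

Every $\omega\in K^{j-1}\otimes Q_{j-1}^0\otimes L$ is a cocycle. The map $\pi\xi_ji$ sends its class to the class of any lift of $\sum_a\mathbf e_a\wedge D_j(y_a)\omega$ to $K^j\otimes Q_j^0\otimes L$. Also $\mathcal H_0(L)=L$ and $\mathcal H_k(L)=L/2^nL$. So the left side of (2) is $\pm2^{b(k-1)}$ times the sum in the lemma. The bound on $n$ lets us cancel this factor. ∎

The use of Koszul cohomology here is in the spirit of the higher congruence modules of [IKM].

## 3. Freeness of homology

In §§3–6 we assume (H). Then $\bar\rho$ has image $S_3$, and the quadratic subfield $\mathbb Q(\sqrt\Delta)$ of $\mathbb Q(V)$ ramifies at $p_0$. In particular $\mathbb Q(V)\cap\mathbb Q(\mu_{2^\infty})=\mathbb Q$.

For $\ell\nmid 2N$, the coefficient $a_\ell=a_\ell(E)$ is odd exactly when $\bar\rho(\mathrm{Frob}_\ell)$ has order 3. Such primes exist with $\ell\equiv1$ modulo any given integer.

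**A group of automorphisms.** Let $w_p$ be the Atkin–Lehner involution at $p\mid N$. Define $W=\prod_{p\mid N}W_p$ by $W_p=\langle w_p\rangle$, with two exceptions.

* If $\Delta<0$ and the type at $p_0$ is not $\mathrm{III}$ or $\mathrm{III}^*$, put $W_{p_0}=1$.
* If $8\mid N$, put $W_2=\langle w_2,\iota\rangle$, with $\iota$ defined as follows. The 2-part of a level structure is a chain of at least three 2-isogenies with cyclic composite, and $\iota$ replaces the last step by the only other possible one. The conjugate $w_2\iota w_2^{-1}$ changes only the first step, so it commutes with $\iota$. Thus $W_2$ is dihedral of order 8.

Let $\mathcal D$ be the set of exact divisors of $N$, including 1, that are supported on the primes with $W_p\neq1$. At an odd prime, types $\mathrm{III}$ and $\mathrm{III}^*$ have conductor exponent 2. Therefore
$$\mathbb Q(\sqrt{-d})\ne\mathbb Q(\sqrt\Delta)\qquad(d\in\mathcal D).\tag{3}$$

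**Auxiliary level.** For a prime $q\nmid N$ with $q\equiv1\pmod{2^{e+2}}$, let $\Theta$ be the quotient of $(\mathbb Z/q)^\times$ of order $2^e$. Let $X_q\to X_0(Nq)$ be the corresponding $\Theta$-cover. It is a quotient of the curve classifying a $\Gamma_0(N)$-structure together with a point of order $q$.

The generators of $W$ lift to $X_q$ by their moduli descriptions. The lifts are defined over $\mathbb Q$ and commute with $\Theta$ and with the Hecke operators away from the level. They satisfy the defining relations of $W$, except that each $w_p^2$ is now an element of $\Theta$.

Let $\mathfrak m$ be the ideal generated by $2$, $T_\ell-a_\ell$ and $\langle\ell\rangle-1$, for odd $\ell$ prime to the level. For a modular curve $X$ put $H(X)=T_2(\operatorname{Jac}X)_{\mathfrak m}$, and put $H=H(X_0(N))$.

By the *ordinary case* we mean that $E$ has good ordinary or multiplicative reduction at 2. In that case let $H'(X)\subset H(X)$ be the submodule on which $I_2$ acts by $\chi$, and put $H'=H'(X_0(N))$.

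**Lemma 2.** *The module $H$ is free over $\mathcal O[W]$. The module $H(X_q)$ is free over $\mathcal O[\Theta]$, and pushforward identifies its coinvariants with $H(X_0(Nq))$. In the ordinary case the same statements hold for $H'$.*

*Proof.* Cohomology has coefficients in $\mathcal O$.

*Free actions give free modules.* Let a 2-group $\Gamma$ act freely on the open modular curve $Y\subset X$, commuting with the Hecke correspondences. Choose $\ell\equiv1$ modulo the level with $a_\ell$ odd. Then $T_\ell-\ell-1\notin\mathfrak m$ kills $H^0(Y)$ and $H^1(Y)/H^1(X)$.

Since $H^j(Y/\Gamma)=0$ for $j\ge2$, the Hecke-equivariant Hochschild–Serre differential
$$d_2:H^a(\Gamma,H^1(Y))\to H^{a+2}(\Gamma,H^0(Y))$$
is injective for $a\ge1$. So $H(X)$ is cohomologically trivial, and hence free over $\mathcal O[\Gamma]$. The same spectral sequence gives $H(X)^\Gamma=H(X/\Gamma)$. By freeness, the norm identifies the coinvariants with this module.

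In the ordinary case $4\nmid N$, so $X$ has a semistable model over $\mathbb Z_2$ [DR]. Let $X_s$ be its geometric special fibre. Then $H^1(X_s)=H^1(X)^{I_2}$. Indeed, the left side is saturated because specialization is onto on fundamental groups. Both sides have rank equal to the toric rank plus the 2-rank of the abelian part of the reduction [SGA7, IX].

Suppose that $\Gamma$ also acts freely on $X_s$. By Artin–Schreier theory, $H^j(X_s/\Gamma)=0$ for $j\ge2$. So $d_2$ is injective on $H^a(\Gamma,H^1(X_s))$ for $a\geq1$. This differential factors through $H^a(\Gamma,H^1(X))$. Hence $H^a(\Gamma,H'(X))$ injects into $H^a(\Gamma,H(X))=0$, and $H'(X)$ is free. Its invariants are $H'(X)\cap H(X/\Gamma)=H'(X/\Gamma)$.

*The group $\Theta$ acts freely.* In any characteristic, automorphisms of elliptic curves have order dividing 12. They therefore have trivial image in $\Theta$. The action on cusps is free, and when $4\nmid N$ the cusps have distinct reductions modulo 2.

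*The group $W$ acts freely at an auxiliary level.* By (3) we can choose distinct primes $\ell_d\nmid2N$, for $d\in\mathcal D$, with $a_{\ell_d}$ odd and $\ell_d$ inert in $\mathbb Q(\sqrt{-d})$. Let $N_1$ be their product. The operator $T_{N_1}$ is invertible on $H$ and factors $W$-equivariantly through $H(X_0(NN_1))$. So $H$ is a direct summand of that module, and likewise for $H'$. It suffices to show that $W$ acts freely at level $NN_1$.

A noncuspidal fixed point of $g\ne1$ gives an elliptic curve with an endomorphism $\gamma$ that preserves a cyclic subgroup of order $N_1$. Its degree is $d$ times a power of 4, for some $d\in\mathcal D$. The power $\gamma^a$ is a rational multiple of an automorphism if $g^a=1$, and is nonscalar if $g^a\neq1$. So $\gamma$ has finite even order modulo $\mathbb Q^\times$.

Some power $\gamma'$ of $\gamma$ therefore satisfies $\gamma'^2=-\deg\gamma'$. It generates $\mathbb Q(\sqrt{-d})$ or $\mathbb Q(\sqrt{-1})$, so it cannot preserve a subgroup of order $\ell_d$ or $\ell_1$ respectively. This contradiction is valid in characteristic 2 as well. Finally, when $4\nmid N$, nontrivial Atkin–Lehner involutions fix no cusp. ∎

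## 4. First-order deformations

Let $\mathbb T$ and $\mathbb T_q$ be the $\mathcal O$-algebras generated on $H$ and $H(X_q)$ by the $T_\ell$ and $\langle\ell\rangle$, for odd $\ell$ prime to the level. They are reduced and finite flat. There are surjections $\mathbb T_q\to\mathbb T\xrightarrow{\lambda}\mathcal O$ with $\lambda(T_\ell)=a_\ell$.

As $\bar\rho$ is absolutely irreducible, Carayol [Cy] gives representations $\rho_q$ and $\rho_{\mathbb T}$ over these rings, with trace $T_\ell$ and determinant $\ell\langle\ell\rangle$ at $\mathrm{Frob}_\ell$. Choose bases so that $\rho_q\mapsto\rho_{\mathbb T}\mapsto\rho$. In the ordinary case, choose them so that $\rho|_{I_2}=\left(\begin{smallmatrix}\chi&*\\0&1\end{smallmatrix}\right)$.

The map $\mathbb T_q[G_{\mathbb Q}]\to\mathrm M_2(\mathbb T_q)$ is onto. Its kernel kills $H(X_q)$, as one sees by decomposing into eigenforms. So the matrix units $e_{ab}$ act compatibly on $H(X_q)$, $H$ and $T$.

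### 4.1. The module $M$

By multiplicity one, $W$ acts on $\phi^*T\subset H$ through a character $\varepsilon:W\to\{\pm1\}$. A subscript $W$ will denote the largest quotient on which $W$ acts through $\varepsilon$.

By Lemma 2, $\phi^*T\subset(\sum_w\varepsilon(w)w)H$. So we have maps
$$i=|W|^{-1}\phi^*:T\to H_W,\qquad \pi=\phi_*:H_W\to T,\qquad \pi i=\mu:=m_E/|W|\in\mathcal O.$$

Outside the ordinary case put $M=e_{11}H_W$ and $L=e_{11}T=\mathcal O$. In the ordinary case put
$$M=H'_W\oplus e_{11}H_W,\qquad L=e_{11}T\oplus e_{11}T=\mathcal O^2.$$
Let a new variable $x$ act by $x(h',h)=(0,e_{12}h')$ in the ordinary case, and by zero otherwise. Put $\lambda(x)=0$.

Then $i$ and $\pi$ induce $\mathbb T[x]$-linear maps $L\to M\to L$ with composite $\mu$. The endomorphism $i\pi/\mu$ is the idempotent of $\mathbb T[1/2]$ belonging to $E$. So some $u\in\mathbb T$ acts on $M$ as $2^bi\pi$, with $b$ depending only on $E$.

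### 4.2. One auxiliary prime

Call $\sigma\in G_{\mathbb Q}$ *admissible* if $\chi(\sigma)=1$, $\bar\rho(\sigma)$ has order 2, and $a=\operatorname{tr}\rho(\sigma)\ne\pm2$. Note that $a$ is even.

For $n$ large, the element
$$t=\operatorname{tr}\rho_{\mathbb T}(\sigma)-a+2^n$$
is not a zero divisor in $\mathbb T$, and $\lambda(t)=2^n$. Choose $e\ge n$ with $2^e\in t\mathbb T$. By Chebotarev, choose $q\nmid2N$ with a Frobenius element $\varphi$ so close to $\sigma$ that
$$q\equiv1\pmod{2^{e+2}},\qquad\rho_{\mathbb T}(\varphi)\equiv\rho_{\mathbb T}(\sigma)\pmod{2^e}.$$
Let $\tau\in I_q$ generate tame inertia, and let $\delta=\det\rho_q(\tau)$ be the corresponding generator of $\Theta$.

Put $H_0=H(X_0(Nq))$. Lemma 2 gives an exact sequence
$$0\to H_0/2^e\xrightarrow{\ \delta-1\ }H(X_q)/(\delta-1)^2\to H_0\to0.$$
Let $\alpha,\beta:X_0(Nq)\to X_0(N)$ be the maps that respectively forget, and divide by, the subgroup of order $q$. Pull the sequence back along $\alpha^*$, and push it out along $\beta_*:H_0/2^e\to H/tH$. We obtain
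$$0\to H/tH\to\widetilde H\to H\to0.\tag{4}$$
In the ordinary case we similarly obtain $\widetilde H'$, with a map $\widetilde H'\to\widetilde H$. Let $\epsilon$ be the composite $\widetilde H\to H\to H/tH\to\widetilde H$, so that $\epsilon^2=0$.

Consider the element
$$y=\delta\operatorname{tr}\rho_q(\varphi)-\operatorname{tr}\rho_q(\varphi\tau)\in\mathbb T_q.$$
It acts on $H(X_q)$ as $U_q(\delta-1)$. This follows from local-global compatibility [DDT, Theorem 3.1]:

* On an eigenform of trivial character, the local representation at $q$ has unramified semisimplification, and both operators vanish.
* On any other eigenform, the local representation is $\chi_1\oplus\chi_2$, with $\chi_1$ unramified, $\chi_1(\varphi)=U_q$ and $\chi_2(\tau)=\delta$.

Now $\beta_*\alpha^*=T_q$ and $\beta_*U_q\alpha^*=q(q+1)$. Hence on $\widetilde H$ and on $\widetilde H'$,
$$\delta=1+(a-2^n)\epsilon,\qquad y=2\epsilon.\tag{5}$$

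Since $a$ is even, each $w_p^2\in\Theta$ acts as $1+2c\epsilon$ for some $c\in\mathcal O$. Replace $w_p$ by $(1-c\epsilon)w_p$. This makes (4) a sequence of $W$-modules, and it splits as such by Lemma 2. The same holds for $\widetilde H'$. Applying the construction of §4.1 thus gives an exact sequence of $\mathbb T_q[x]$-modules
$$0\to M/tM\to\widetilde M\to M\to0.$$

Let $D$ be the associated map of §2. On $\mathbb T_q$ it takes scalar values: in the ordinary case, the map $e_{11}:\widetilde H'_W\to e_{11}\widetilde H_W$ identifies the two diagonal entries. Write $d:\mathbb T_q\to\mathcal O/2^n$ for this scalar derivation. In the ordinary case, define $d(x)$ by $D(x)=\left(\begin{smallmatrix}0&0\\d(x)&0\end{smallmatrix}\right)$. Otherwise put $d(x)=0$.

**Lemma 3.** *For $n$ large in terms of $E$ and $\sigma$:*

1. *$d(\det\rho_q(g))\equiv0\pmod{2\mu}$ for all $g\in G_{\mathbb Q}$.*
2. *$d(\rho_q(\tau))\equiv\mu\rho(\sigma)\pmod{2\mu}$.*
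3. *In the ordinary case, $d(\rho_q(g)_{21})=(\chi(g)-1)\,d(x)$ for $g\in I_2$.*

*Proof.* By (5), $d(\delta)=\mu a$ and $d(y)=2\mu$. The first equality gives assertion 1.

Put $Y=d(\rho_q(\tau))$ and $\Phi=\rho(\sigma)$, and work modulo $2^n$. We have $\operatorname{tr}Y=d(\delta)=\mu\operatorname{tr}\Phi$. Differentiating the definition of $y$ gives $2\mu=\mu a^2-\operatorname{tr}(\Phi Y)$. Thus $\operatorname{tr}(\Phi Y)=\mu\operatorname{tr}(\Phi^2)$.

The tame relation gives $\Phi Y\Phi^{-1}=qY=Y$. As $\Phi$ is nonscalar modulo 2, $Y$ is a linear combination of $1$ and $\Phi$. The trace form on this basis has determinant $a^2-4\neq0$. Hence $(a^2-4)(Y-\mu\Phi)=0$, which gives assertion 2.

For $h\in\widetilde H'_W$ and $g\in I_2$ we have $gh=\chi(g)h$. Apply $e_{12}$ to this equality in $\widetilde H_W$:
$$\rho_q(g)_{21}\,e_{11}h=\big(\chi(g)-\rho_q(g)_{22}\big)\,e_{12}h.$$
Take $h$ to lift the image under $i$ of the first basis vector of $T$, and apply $\pi$. This gives assertion 3. ∎

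### 4.3. Several auxiliary primes

Let $\sigma_1,\dots,\sigma_k$ be admissible. Choose $n$ large, and then distinct primes $q_j$ as in §4.2, with associated $\tau_j$ and $d_j$. Let $R$ be the fibre product of the rings $\mathbb T_{q_j}$ over $\mathbb T$. The $\rho_{q_j}$ combine to a representation $\rho_R$ over $R$. We view each $d_j$ as a derivation of $R$.

**Proposition 4.** *Suppose $k>v(\mu)$. There are integers $n_j$, not all even, and a derivation $\partial:R\to\mathcal O/2^{n-v(\mu)}$ with the following properties. Let $c$ be the cocycle $\partial(\rho_R)\rho^{-1}$, and let $\bar c$ be its reduction modulo 2. Then:*

1. *$\operatorname{tr}\bar c=0$.*
2. *$\bar c(\tau_j)=n_j\bar\rho(\sigma_j)$.*
3. *In the ordinary case, $\bar c_{21}$ vanishes on $I_2$.*

*Proof.* Put $\nu=v(\mu)$ and apply Lemma 1 to $R[x]$. It shows that every $k\times k$ minor of the matrix $(d_j(r))$, with columns indexed by $r\in R\cup\{x\}$, is divisible by $2^{\nu(k-1)}$. For a minor containing the column $x$, read off the lower left entry in Lemma 1.

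Lift the columns to $\mathcal O^k$, and consider the lattice they span together with $2^n\mathcal O^k$. The valuations of its $k$ elementary divisors have sum at least $\nu(k-1)>k(\nu-1)$. So one of them is at least $\nu$.

Hence there are integers $n_j$, not all even, such that $\sum n_jd_j$ is divisible by $\mu$ on $R\cup\{x\}$. Put $\partial=\mu^{-1}\sum n_jd_j$. The assertions follow from Lemma 3, since $\rho_{q_l}$ is unramified at $q_j$ for $l\ne j$. ∎

## 5. Bounding a Selmer group

For $p\le\infty$, let $\mathcal K_p\subset H^1(\mathbb Q_p,V)$ be the Kummer image of $E(\mathbb Q_p)$. It is its own orthogonal complement under the Tate pairing. Define subspaces $\mathcal F_p\subset\mathcal K_p$, of codimension $\kappa_p$, as follows.

| Place | $\mathcal F_p$ | $\kappa_p$ |
|---|---|---|
| good | $\mathcal K_p$ | $0$ |
| multiplicative | image of $\mathbb Z_p^\times$ via the toric $\mu_2\subset V$ | at most $1$; $0$ if $\operatorname{ord}_p\Delta$ is odd |
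| odd additive | $0$ | $1$ for $\mathrm{III},\mathrm{III}^*$; at most $2$ for $\mathrm I_n^*$; otherwise $0$ |
| $p=2$, $v(N)=2$ | unramified classes | $1$ |
| $p=2$, $v(N)\geq3$ | $0$ | at most $3$ |
| $\infty$ | $0$ | $1$ if $\Delta>0$; otherwise $0$ |

To verify the table, recall that $\dim\mathcal K_p=\dim E(\mathbb Q_p)[2]$ for odd $p$, and that $\dim\mathcal K_2=\dim E(\mathbb Q_2)[2]+1$.

* At a multiplicative prime, $\mathcal F_p$ is the Kummer image of $E^0(\mathbb Q_p)$. The component group is cyclic of order dividing $\operatorname{ord}_p\Delta$.
* At an odd additive prime, $E(\mathbb Q_p)[2]$ is the 2-torsion of the component group.
* If $v(N)=2$, the type at 2 is $\mathrm{IV}$ or $\mathrm{IV}^*$ [Pa]. The component group has odd order, so unramified classes lie in $\mathcal K_2$. They form a space of dimension $\dim E(\mathbb Q_2)[2]$.

Let $S(E)\subset\operatorname{Sel}_2(E)$ be the subgroup defined by the local conditions $\mathcal F_p$.

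**Proposition 5.** $\ \dim S(E)+\log_2|W|\le v(m_E)$.

*Proof.* Let $s_1,\dots,s_k$ be cocycles representing a basis of $S(E)$, and suppose that $k>v(\mu)$.

**Step 1: choice of the $\sigma_j$.** Let $F=\mathbb Q(V,\mu_{2^\infty})$. Its Galois group is $S_3\times\mathbb Z_2^\times$. Since $V^{A_3}=0$, we have $H^1(\operatorname{Gal}(F/\mathbb Q),V)=0$. As $V$ is absolutely irreducible, the map $(s_1,\dots,s_k):G_F\to V^k$ is therefore onto.

So there are elements $\sigma_j\in\ker\chi$, with $\bar\rho(\sigma_j)$ of order 2, such that
$$s_l(\sigma_j)\notin(\sigma_j-1)V\iff l=j.\tag{6}$$
These conditions are open in $\ker\chi$. If $E$ has no complex multiplication, Serre's open image theorem lets us also arrange $\operatorname{tr}\rho(\sigma_j)\ne\pm2$. In the CM case this is automatic, because $\rho(\sigma_j)$ is semisimple and nonscalar.

Apply Proposition 4, with the Frobenius elements so close to the $\sigma_j$ that (6) holds for them too. Every requirement on the size of $n$ below depends only on $E$.

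**Step 2: a class in $H^1(\mathbb Q,V)$.** Define
$$\theta:\mathfrak{sl}_2(\mathbb F_2)\to V,\qquad\begin{pmatrix}a&b\\c&a\end{pmatrix}\mapsto\begin{pmatrix}b\\c\end{pmatrix}.$$
This map kills scalars and sends each nonzero nilpotent to the nonzero vector in its kernel. So it is independent of the basis and Galois-equivariant.

Put $z=\theta(\bar c)\in H^1(\mathbb Q,V)$. By Proposition 4, $z$ is ramified at $q_j$ exactly when $n_j$ is odd. Fix $j$ with $n_j$ odd.

At each $q_l$, the unramified classes form a line that is its own orthogonal complement. By (6), the local pairing $\langle z,s_j\rangle_{q_l}$ is nonzero exactly when $l=j$. We will show that $z\perp\mathcal F_p$ at every other place. This contradicts the reciprocity law $\sum_p\langle z,s_j\rangle_p=0$.

There is nothing to prove if $\mathcal F_p=0$. At the remaining odd good primes, $z$ is unramified. Three kinds of places are left.

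**Step 3: multiplicative primes.** Use a basis whose first vector spans the toric line. The image of $z$ in $H^1(\mathbb Q_p,V/\mu_2)$ is the character $\bar c_{21}$. It suffices to show that this character is unramified, since it then pairs trivially with units.

For $p=2$ this is part 3 of Proposition 4. For odd $p$, inertia acts unipotently in every eigenform that occurs. So $\rho_R(g)$ has trace 2 and determinant 1, where $g$ generates tame inertia at $p$. Write $\rho(g)=\left(\begin{smallmatrix}1&r\\0&1\end{smallmatrix}\right)$, where $r\ne0$. Differentiating the trace and determinant gives $r\,c_{21}(g)=0$. Hence $\bar c_{21}(g)=0$ for $n$ large.

**Step 4: good reduction at 2.** We use Fontaine's theorem [Fo]. If $K/\mathbb Q_2$ has ramification index $e_K$, then the upper ramification groups $G_K^u$ with $u>2e_K-1$ act trivially on every finite flat group scheme over $\mathcal O_K$ that is killed by 2. Write $I^u=G_{\mathbb Q_2}^u$.

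The representation $(1+\epsilon\bar c)\bar\rho$ over $\mathbb F_2[\epsilon]/(\epsilon^2)$ is a quotient of $\rho_R^{\oplus2}$. The latter is a lattice in a sum of rational Tate modules of abelian varieties with good reduction at 2. So $(1+\epsilon\bar c)\bar\rho$ is finite flat, and $\bar c$ vanishes on $I^u$ for $u>1$.

Suppose $E$ is ordinary. Then $\bar c_{21}(I_2)=0$, so $z|_{I_2}$ comes from the character $\bar c_{12}:I_2\to\mu_2$. This character is trivial on $I^2$, so it is the Kummer class of a unit. Thus $z$ lies in the Kummer image of $E$ over $\mathbb Q_2^{\rm ur}$. Since $H^1(\mathbb Q_2^{\rm ur}/\mathbb Q_2,E)=0$, we get $z\in\mathcal K_2$.

Suppose $E$ is supersingular, and put $K=\mathbb Q_2(2^{1/3})$. Locally $V\oplus\mathbb F_2=\operatorname{Ind}_K^{\mathbb Q_2}\mathbb F_2$, and $I^u=G_K^{3u}$ for $u>0$. The quadratic characters that are trivial on all $I^u$ with $u>1$ form a space of dimension 3 over $K$, and of dimension 2 over $\mathbb Q_2$. By Shapiro's lemma, the classes in $H^1(\mathbb Q_2,V)$ with this property form a line. The classes in the line $\mathcal K_2$ are flat, so the two lines coincide. Again $z\in\mathcal K_2$.

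**Step 5: $v(N)=2$.** The newforms that occur have characters unramified at 2. If such a form has conductor exponent 2 at 2, its local parameter is tame and irreducible, with inertia acting through a group of order 3. So every form that occurs, except those of conductor exponent 1, has good reduction over $K=\mathbb Q_2(2^{1/3})$. Let $\mathfrak a\subset R$ be the ideal of elements that vanish on all these potentially good forms.

The reduction of $E$ over $K$ has an automorphism of order 3, so it is supersingular. Hence there is $g\in I_2$ with $\operatorname{tr}\rho(g)\neq1+\chi(g)$. The element $r=\operatorname{tr}\rho_R(g)-1-\chi(g)$ vanishes on every form of conductor exponent 1. Thus $r\mathfrak a=0$, which gives $\lambda(r)\partial(\mathfrak a)=0$.

For $n$ large, $\partial\bmod2$ therefore factors through $R/\mathfrak a$. So $(1+\epsilon\bar c)\bar\rho$ is finite flat over $K$. By Fontaine's theorem, $z$ vanishes on $I^2=G_K^6$.

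Any unramified class is the corestriction of an unramified class with values in $V^{I_2}$, taken over an unramified extension on which $V^{I_2}$ is trivial. Its pairing with $z$ is then a sum of Hilbert symbols over that extension. In each symbol one entry is unramified. The other is trivial on $I^2$, so it is the class of a unit. All these symbols vanish. ∎

## 6. Proof of Theorem B

We remove the primes of type $\mathrm I_n^*$ by twisting. Put $p^*=(-1)^{(p-1)/2}p$. The norm formula below appears in [Wa]. The comparison of lattices follows the proof of Ihara's lemma in [Ri].

**Lemma 6.** *Let $E_0$ satisfy (H) and be semistable at the odd prime $p$. Let $E_1$ be its twist by $p^*$. Then*
$$v(m_{E_1})\ge v(m_{E_0})+\dim E_1(\mathbb Q_p)[2].$$

*Proof.* For $l=0,1$, let $f_l$ be the newform of $E_l$, with level $N_l$ and period lattice $\Lambda_l$. Up to an odd factor, $m_{E_l}=4\pi^2\|f_l\|^2/\operatorname{covol}(\Lambda_l)$, where the Petersson norm is taken on $X_0(N_l)$. The Rankin–Selberg formula gives
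$$\frac{p\,\|f_1\|^2}{\|f_0\|^2}=\begin{cases}(p-1)\big((p+1)^2-a_p(E_0)^2\big)&\text{if }p\nmid N_0,\\ p^2-1&\text{if }p\mid N_0.\end{cases}$$
This integer is divisible by 8 if $E_1(\mathbb Q_p)[2]\ne0$. So it suffices to show that $\sqrt{p^*}\Lambda_1=\Lambda_0$ after tensoring with $\mathbb Z_{(2)}$. From now on the lattices are so tensored.

Put $\{r\}_l=2\pi \mathrm i\int_\infty^rf_l(z)\,dz$ for $r\in\mathbb P^1(\mathbb Q)$. Apply $T_\ell-\ell-1$, with $\ell\equiv1\pmod{N_1}$ and $a_\ell$ odd. This shows that these symbols lie in $\Lambda_l$, and hence span it. Moreover
$$\sqrt{p^*}\,\{r\}_1=\sum_{a=1}^{p-1}\Big(\frac ap\Big)\{r+a/p\}_0.$$
So $\sqrt{p^*}\Lambda_1\subset\Lambda_0$.

Suppose the inclusion is proper. Compose $\{\cdot\}_0$ with a nonzero map $\Lambda_0\to\mathbb F_2$ that kills the sublattice. The resulting function $h$ satisfies $h(r)=\sum_{a=0}^{p-1}h(r+a/p)$. So it is invariant under translation by $1/p$. Modulo constants, $h$ is also invariant under $\Gamma_0(N_0)$, and under $w_p$ if $p\mid N_0$.

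Let $N'$ be the prime-to-$p$ part of $N_0$, and put $\Gamma^*=\operatorname{diag}(p,1)^{-1}\Gamma_0(N')\operatorname{diag}(p,1)$. The group $\Gamma^*$ is generated by its maximal subgroup $\Gamma_0(N'p)$ and the translation by $1/p$. It is conjugate to $\Gamma_0(N')$ under $w_p$. So both $\Gamma^*$ and $\Gamma_0(N')$ fix $h$ modulo constants. Together they generate the subgroup of $\mathrm{SL}_2(\mathbb Z[1/p])$ of matrices that are upper triangular modulo $N'$.

The map $\gamma\mapsto h(\gamma\infty)$ is a homomorphism on this group. By the congruence subgroup property [Se], it vanishes on a principal congruence subgroup. Its restriction to $\Gamma_0(N_0)$ is therefore killed by $T_\ell-\ell-1$ for all $\ell\equiv1$ modulo some integer. But this restriction is nonzero, and $T_\ell$ acts on it by $a_\ell$, which we may take to be odd. This is a contradiction. ∎

*Proof of Theorem B.* Let $D$ be the product of the $p^*$ over the odd primes at which $E$ has type $\mathrm I_n^*$ with $n\ge0$. Let $E_0$ be the twist of $E$ by $D$. It is semistable at the primes dividing $D$, and it satisfies the same hypotheses as $E$. Identify $E_0[2]$ with $E[2]$, and let $W$ and $\kappa_p$ refer to $E_0$.

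At a finite prime not dividing $D$ the twist is unramified, and it changes neither $\mathcal F_p$ nor $\dim\mathcal K_p$. These are also unchanged at $\infty$. At $p\mid D$, impose the zero local condition on $\operatorname{Sel}_2(E)$. We obtain
$$\dim\operatorname{Sel}_2(E)\le\dim S(E_0)+\sum_{p\le\infty}\kappa_p+\sum_{p\mid D}\dim E(\mathbb Q_p)[2].$$

The curve $E_0$ has no odd prime of type $\mathrm I_n^*$. By the table, $\kappa_p\le\log_2|W_p|$ at every bad prime. If $\Delta<0$, then $\kappa_\infty=0$. If $\Delta>0$ and the type at $p_0$ is not $\mathrm{III}$ or $\mathrm{III}^*$, then $\kappa_\infty+\kappa_{p_0}=1=\log_2|W_{p_0}|$.

So $\sum\kappa_p\le\log_2|W|$ in these cases, and $\sum\kappa_p\le\log_2|W|+1$ always. Now apply Proposition 5 to $E_0$, and Lemma 6 to each prime dividing $D$. ∎

## 7. Proof of Theorem A

Let $E$ be semistable, of rank $r$. Suppose first that $E(\mathbb Q)[2]=0$. No cubic field is unramified outside 2, so $E[2]$ ramifies at an odd prime $p_0$. The reduction there is multiplicative, and $\operatorname{ord}_{p_0}\Delta$ is odd. Theorem B applies.

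Now suppose $E(\mathbb Q)[2]\ne0$. We may assume that $E$ is optimal, that $r\ge1$, and that $\phi(\infty)=0$. Let $\omega$ be the number of primes dividing $N$. In this section $W\cong(\mathbb Z/2)^\omega$ is the full Atkin–Lehner group of $X=X_0(N)$. We sharpen the comparison of descent with Atkin–Lehner involutions used in [CE, DK, CP].

### 7.1. Descent

Let $P$ be a rational point of order 2, and let $\psi:E\to E'=E/\langle P\rangle$. Regard
$$B=E'(\mathbb Q)/\psi E(\mathbb Q),\qquad B'=E(\mathbb Q)/\hat\psi E'(\mathbb Q)$$
as subgroups of $\mathbb Q^\times/\mathbb Q^{\times2}$. We use the following standard facts.

* $\dim B+\dim B'=r+2$.
* At good primes, including 2, all elements of $B$ and $B'$ have even valuation.
* At $p\mid N$, the group $B'$ is unramified if $P\in E^0(\mathbb Q_p)$, and $B$ is unramified otherwise. This follows from Tate's uniformization.
* $B$ and $B'$ are orthogonal under the real Hilbert symbol. So at most one of them contains a negative number.

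Hence $r+2\le\omega+1$, that is, $r\le\omega-1$.

### 7.2. The cusps

Since $r\ge1$, we have $L(E,1)=0$ by [KL]. Thus $\phi(0)=\phi(\infty)=0$.

Let $E(\mathbb Q)^0$ be the group of rational points that lie in every $E^0(\mathbb Q_p)$. At $p\mid N$, the smooth locus of the Deligne–Rapoport fibre has two components, which contain the cusps $0$ and $\infty$. All cusps reduce into this locus. By the Néron mapping property, $\phi$ sends every cusp into $E(\mathbb Q)^0$. These images are torsion by the Manin–Drinfeld theorem.

For $w\in W$ we have $\phi\circ w=\varepsilon(w)\phi+\phi(w\infty)$, with $\varepsilon(w)=\pm1$. On $W^+=\ker\varepsilon$, the map $w\mapsto\phi(w\infty)$ is a homomorphism to $E(\mathbb Q)^0[2]$. This group has order at most 2, since it embeds in the torus at a bad prime.

Let $W_0$ be the kernel. Then $\phi$ factors through $X/W_0$, so $|W_0|$ divides $m_E$. Also $|W_0|\ge2^{\omega-2}$. We are done unless
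$$r=\omega-1,\qquad[W:W^+]=[W^+:W_0]=2.$$

Assume this, and take $P$ to be the point of order 2 in $E(\mathbb Q)^0$. Then $\psi\phi$ induces a map $\phi^+:X^+=X/W^+\to E'$, and
$$m_E=2^{\omega-2}\deg\phi^+.$$
It remains to prove that $\deg\phi^+$ is even. Let $\eta$ and $\eta'$ be Néron differentials on $E$ and $E'$. Then $\psi^*\eta'$ is either $\pm2\eta$ or $\pm\eta$.

### 7.3. The case $\psi^*\eta'=\pm2\eta$

Let $\mathcal X/\mathbb Z_2$ be the Deligne–Rapoport model. Its quotient $\mathcal X^+=\mathcal X/W^+$ is semistable [Liu, 10.3.48]. So the lattice $\Omega$ of Néron differentials of $\operatorname{Jac}X^+$ over $\mathbb Z_2$ is the module of sections of the dualizing sheaf of $\mathcal X^+$ [BLR, §9.7].

The differential $(\phi^+)^*\eta'$ lies in $\Omega$. Its pullback to the smooth locus of $\mathcal X$ is $\pm2\phi^*\eta$, which vanishes modulo 2. The map $\mathcal X\to\mathcal X^+$ is étale along the cusps, and the cusps meet every component of the special fibre. Hence $(\phi^+)^*\eta'\in2\Omega$.

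Pull back along $E'\to\operatorname{Jac}X^+$. We find that $(\deg\phi^+)\eta'\in2\mathbb Z_2\eta'$, so $\deg\phi^+$ is even.

### 7.4. The case $\psi^*\eta'=\pm\eta$

At a bad prime, $\psi$ is squaring on the torus. Since $\psi$ is étale at 2, the conductor $N$ is odd and $B$ is unramified at 2. So $B\subset\langle p^*:p\mid N\rangle$ and $B'\subset\{\pm1\}$. Both inclusions are equalities, because $r=\omega-1$. The real Hilbert symbol then shows that
$$p\equiv1\pmod4\quad\text{for every }p\mid N.\tag{7}$$

*The group $E(\mathbb Q)^0$ has no point of order 4.* The point $P$ is integral on a minimal model. We may therefore write that model as
$$y^2+xy=x^3+a_2x^2+a_4x,\qquad P=(0,0).$$
As $P$ is nonsingular modulo every prime, $a_4=\pm1$. Put $b=4a_2+1$.

Suppose $Q=(x,y)\in E(\mathbb Q)^0$ satisfies $2Q=P$. The duplication formula gives $x^2=a_4$. So $a_4=1$, $x=\pm1$ and $(2y+x)^2=b\pm8$. Modulo a prime dividing $2y+x$, the point $P=2Q$ would reduce to zero, which is impossible. Hence $b\pm8=1$, and $\Delta=b^2-64\in\{-15,17\}$. But the curves of conductors 15 and 17 have rank zero.

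*A fibre of even degree.* Choose $w\in W\setminus W^+$. By the preceding claim, $\psi\phi(w\infty)$ has odd order. So it equals $2Z$ for some $Z\in E'(\mathbb Q)$, and $\phi^+\circ w=2Z-\phi^+$.

The divisor $(\phi^+)^*Z$ is therefore stable under $w$ and under $G_{\mathbb Q}$. Its points that are not fixed by $w$ come in pairs. So it suffices to show that every fixed point of $w$ on $X^+$ has a Galois orbit of even size.

Such a point is the image of a point $(A,C)\in X$ fixed by some $w_d$ with $d>1$. By (7), $d\equiv1\pmod4$. So $A$ has complex multiplication by the maximal order $\mathbb Z[\sqrt{-d}]$ of $K=\mathbb Q(\sqrt{-d})$. Also $C=A[\mathfrak n]$ for an ideal $\mathfrak n$ of norm $N$.

By the theory of complex multiplication, $G_K$ fixes $\mathfrak n$ and moves $A$ through the whole class group $\mathrm{Cl}(K)$. The involution $w_p$ moves $A$ by the class of the prime $\mathfrak p\mid\mathfrak n$ above $p$, and replaces $\mathfrak p$ by $\bar{\mathfrak p}$ in $\mathfrak n$. The primes dividing $N/d$ split in $K$. So the elements of $W$ that preserve $\mathfrak n$ are generated by the $w_p$ with $p\mid d$.

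The $G_K$-orbit of the image of $(A,C)$ in $X/W$ thus has size
$$\big[\mathrm{Cl}(K):\langle[\mathfrak p]:p\mid d\rangle\big].$$
Let $d$ have $g$ prime factors. The displayed subgroup has order dividing $2^{g-1}$, because $\prod_{p\mid d}\mathfrak p=(\sqrt{-d})$. The discriminant $-4d$ has $g+1$ prime factors, so $2^g$ divides $|\mathrm{Cl}(K)|$ by genus theory. The index is therefore even.

It follows that the $G_{\mathbb Q}$-orbit of our point on $X^+$ has even size. So $\deg\phi^+$ is even, and Theorem A is proved. ∎
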